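\documentclass{amsart}

\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true]{hyperref}

\title[Symplectic monodromy of cubic threefolds]{Cubic threefolds, hyperk\"ahler fourfolds and their symplectic monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Fano}[1]{{\rm F}(#1)}
\newcommand{\HH}{{\rm H}}
\newcommand{\HF}{{\rm HF}}
\newcommand{\id}{{\rm id}}
\newcommand{\chordal}{{\rm c}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PU}{PU}
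\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\IntJac}{IJ}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We first show that the group of smoothly trivial symplectic mapping classes of a cubic threefold surjects onto $\IZ^{132}$, by constructing a Johnson homomorphism from pseudo-holomorphic Fano surfaces. We then turn to the hyperk\"ahler fourfold with an automorphism of order three attached to the cubic. Up to a finite group its smooth monodromy is a lattice acting on the $10$-dimensional ball, and we prove that its symplectic monodromy also determines, up to sign, that of the intermediate Jacobian. Chordal degenerations give, on both manifolds, free groups of smoothly trivial symplectic mapping classes of positive Floer entropy. Finally, we find infinitely many Lagrangian spheres in the cubic threefold which are smoothly isotopic but not Lagrangian isotopic.
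\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to compare the smooth and the symplectic monodromy of two families which, by a theorem of Boissi\`ere--Camere--Sarti~\cite{BCS}, have the same moduli space. One consists of the smooth cubic threefolds $C\subset\IP^4$. The other consists of the Fano varieties of lines $X$ of the triple covers of $\IP^4$ branched along them. These are hyperk\"ahler fourfolds, with an automorphism $\sigma$ of order three whose fixed locus is the Fano surface~$\Fano C$.

This moduli space has two period maps. The periods of $X$ lie in the $10$-dimensional ball quotient of Allcock--Carlson--Toledo~\cite{ACT} and Looijenga--Swierstra~\cite{LS}, and the periods of $C$ give the intermediate Jacobian~\cite{CG}. By playing one against the other, Carlson--Toledo~\cite{CT} found that many loops in the moduli space act trivially on the cohomology of $C$. Smooth topology can say little about such loops: by results of Kreck--Su~\cite{KS6,KSHK}, the mapping classes acting trivially on cohomology form a virtually abelian group of rank at most $10$ for $C$, and a finite group for $X$.

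The monodromy also preserves the K\"ahler forms. For a closed symplectic manifold $M$ we put
$$
\cK(M):=\ker\bigl(\pi_0\Symp(M)\to\pi_0\Diff(M)\bigr).
$$
Throughout, ``symplectic'' refers to the K\"ahler form, and never to the holomorphic $2$-form of $X$. In even complex dimension, powers of Dehn twists often give elements of $\cK(M)$ of infinite order, as shown by Seidel~\cite{Seidel} and Tonkonog~\cite{Tonkonog}; for K3 surfaces see also Sheridan--Smith~\cite{SS}. On a cubic threefold this source is not available, because the twist along a vanishing cycle already has infinite order on homology. Smith has treated the intersection of two quadrics in $\IP^5$ by relating it to a curve of genus two~\cite{SmithQuadrics}, and has shown that the monodromy of cubic threefolds does not factor through the mapping class group of genus five~\cite{SmithCubic}. To our knowledge it was not known whether $\cK(C)$ is infinite. After fixing the notation in Section~\ref{s_mono}, we prove in Section~\ref{s_johnson}:

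\begin{theorem}\label{th_main1}
Let $C$ be a smooth cubic threefold. There is a surjective homomorphism $\cK(C)\to\IZ^{132}$. The elements of $\cK(C)$ which are monodromies of loops of smooth cubic threefolds map onto a subgroup of finite index.
\end{theorem}

The homomorphism records how the surface of pseudo-holomorphic lines moves inside the intermediate Jacobian. It is modelled on Johnson's homomorphism for surfaces~\cite{Johnson} and on its relation with the Ceresa cycle, explained by Hain~\cite{Hain}. The use of parametrized moduli spaces to study symplectomorphism groups goes back to Kronheimer~\cite{Kronheimer} and L\^e--Ono~\cite{LO}. The nonvanishing comes from a Hodge-theoretic result of Collino--Naranjo--Pirola~\cite{CNP}.

In Section~\ref{s_degen} we study the two kinds of degenerations which form the hyperplane arrangement in the ball. The tool is an inequality of Tonkonog~\cite{Tonkonog}, and we follow his idea of detecting a symplectomorphism on the fixed locus of a symmetry. Denote by $\Pi$ the fundamental group of the space of smooth cubic forms, by $m_C$ and $m_X$ the symplectic monodromies, and by $\IP\Gamma\subset\PU(10,1)$ the lattice of~\cite{ACT}. Using nodal degenerations we obtain:

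\begin{theorem}\label{th_main2}
The monodromies of the two period maps induce a homomorphism
$$
m_X(\Pi)\longrightarrow\IP\Gamma\times\PSp_{10}(\IZ)
$$
whose image has finite index. It maps $m_X(\Pi)\cap\cK(X)$ onto a subgroup of finite index of the second factor.
\end{theorem}

A chordal degeneration has finite monodromy for both period maps, but symplectic topology still detects it. The Floer entropy, defined in Section~\ref{ss_floer}, measures the exponential growth of the Floer cohomology of the iterates.

\begin{theorem}\label{th_main3}
The monodromy of a general chordal degeneration has infinite order in $\pi_0\Symp(C)$ and in $\pi_0\Symp(X)$. Moreover, $\Pi$ contains a free group of rank two whose nontrivial elements act, on both $C$ and $X$, by smoothly trivial symplectic mapping classes of positive Floer entropy. In particular $\cK(C)$ and $\cK(X)$ contain nonabelian free groups.
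\end{theorem}

Lastly, in Section~\ref{s_spheres} we evaluate the homomorphism of Theorem~\ref{th_main1} on differences of Dehn twists:

\begin{corollary}\label{cor_main4}
Every homologically nontrivial Lagrangian sphere in a smooth cubic threefold is smoothly isotopic to infinitely many Lagrangian spheres, no two of which are Lagrangian isotopic.
\end{corollary}

These results are lower bounds for the symplectic monodromy groups and do not determine them. In particular, we do not prove that the orbifold fundamental group of the moduli space injects into $\pi_0\Symp(C)$, nor that its representation onto $\IP\Gamma$ factors through $m_C$.

\section{Monodromy of cubic threefolds and of Fano varieties of lines}\label{s_mono}

\subsection{The two families}\label{ss_families}

Let $\cU$ be the space of cubic forms $f(x_0,\ldots,x_4)$ defining a smooth threefold $C_f\subset\IP^4$. The cubic fourfold $Y_f$ of equation $f+x_5^3=0$ is then smooth, and its variety of lines $X_f$ is a hyperk\"ahler manifold of $K3^{[2]}$-type~\cite{BD}. Multiplication of $x_5$ by a primitive third root of unity induces the automorphism $\sigma$ of $X_f$, and $X_f^\sigma=\Fano{C_f}$ (see~\cite[Section~2]{BCS}). We fix a base point in $\cU$, we write $C$ and $X$ for the fibres over it, and we put $\Pi:=\pi_1(\cU)$.

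We endow $C_f$ and $X_f$ with the restrictions of the Fubini--Study forms of $\IP^4$ and of the Pl\"ucker space. On each total space we get a closed $2$-form which is nondegenerate on the fibres, hence a symplectic connection. Parallel transport defines
$$
m_C\colon\Pi\longrightarrow\pi_0\Symp(C),\qquad m_X\colon\Pi\longrightarrow\pi_0\Symp(X).
$$
A unitary transformation which preserves all the fibres over a loop preserves the connection, so it commutes with parallel transport along this loop. In particular the parallel transports on $X$ commute with $\sigma$.

\subsection{The two period maps}\label{ss_periods}

Put $H:=\HH_3(C,\IZ)\cong\IZ^{10}$. The monodromies of the intermediate Jacobian and of the period map to the ball are
$$
\rho_J\colon\Pi\longrightarrow\Sp(H),\qquad\rho_B\colon\Pi\longrightarrow\Orth(\HH^2(X,\IZ)).
$$
By Beauville~\cite[Th\'eor\`eme~4]{Beauville}, the group $\Gamma_J:=\rho_J(\Pi)$ is the stabilizer of a quadratic form on $H/2H$. It therefore has finite index in $\Sp(H)$, is Zariski dense, and contains $-\id$. The primitive part of $\HH^2(X,\IZ)$ is identified by~\cite{BD} with the primitive cohomology of the cubic fourfold, and the image of $\rho_B$ acts on the ball through the lattice $\IP\Gamma$, with finite kernel (see~\cite{ACT} and~\cite[Section~3]{BCS}).

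We shall use two kinds of loops. A \emph{nodal loop} is a meridian of the discriminant. Its image under $\rho_J$ is a nontrivial transvection. Its image under $\rho_B$ has finite order, since the fourfold acquires an $A_2$-singularity. For the second kind, consider the chordal cubic
$$
f_\chordal:=\det\begin{pmatrix}x_0&x_1&x_2\\x_1&x_2&x_3\\x_2&x_3&x_4\end{pmatrix},
$$
which has transversal $A_1$-singularities along the rational normal quartic $\cR$. If a cubic form $f'$ cuts $\cR$ in $12$ distinct points, then $f_\chordal+tf'\in\cU$ for small $t\neq0$, locally uniformly in $f'$. A \emph{chordal loop} is obtained by letting $t$ turn once around~$0$. The set of such $f'$ is connected, so all chordal loops are conjugate in $\Pi$. Along such a pencil both period maps have a limit in the interior of their target, by Collino~\cite{Collino} for the intermediate Jacobian and by~\cite{ACT,LS} for the ball. Hence a chordal loop has finite order under $\rho_J$ and under $\rho_B$.

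\subsection{Smooth mapping classes}

Denote by $\Tor(M)\subset\pi_0\Diff(M)$ the subgroup acting trivially on $\HH^\ast(M,\IZ)$.

\begin{theorem}[Kreck--Su~\cite{KS6,KSHK}]\label{th_KS}
There is a homomorphism $\Tor(C)\to\IZ^{10}$ with finite kernel. The group $\Tor(X)$ is finite.
\end{theorem}

The smooth monodromy maps $\ker\rho_J$ to $\Tor(C)$. It also maps $\ker\rho_B$ to $\Tor(X)$, because the cohomology of $X$ is torsion free and is generated over $\IQ$ in degree two.

\section{Fano surfaces and a Johnson homomorphism}\label{s_johnson}

We regard $\wedge^kH$ as the group of alternating $k$-forms on $\HH^3(C,\IZ)$, and we denote by $\theta\in\wedge^2H$ the intersection form. The space
$$
V:=\wedge^5H_\IQ\big/\bigl(\theta\wedge(\wedge^3H_\IQ)\bigr)
$$
is the fifth fundamental representation of $\Sp_{10}$. It is irreducible, of dimension $252-120=132$, and $-\id$ acts on it by $-1$. The image of $\wedge^5H$ is a lattice $V_\IZ\subset V$.

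\subsection{Two lemmas on pseudo-holomorphic lines}

Let $B$ be a compact oriented manifold, possibly with boundary, and let $\cE\to B$ be a smooth bundle with fibre $C$ and structure group $\Symp(C)$. Let $J=(J_b)_{b\in B}$ be a family of tame almost complex structures on the fibres. A \emph{line} is an unparametrized $J_b$-holomorphic sphere in a fibre $\cE_b$ whose class is the generator of positive area of $\HH_2(\cE_b,\IZ)\cong\IZ$. We denote by $\cF(\cE,J)$ the space of all lines. We call $J$ \emph{regular} if the linearized Cauchy--Riemann operator, including the variation of $b$, is surjective at every line. We also require this of the restriction of $J$ to $\partial B$.

\begin{lemma}\label{lem_moduli}
\begin{enumerate}
\item Every regular family over $\partial B$ extends to a regular family over~$B$.
\item If $J$ is regular, then $\cF(\cE,J)$ is a compact oriented manifold of dimension $4+\dim B$, whose boundary is the space of lines over $\partial B$.
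\item If $\cE$ is induced by a smooth map $B\to\cU$, then the given complex structures form a regular family, and $\cF(\cE,J)$ is the bundle of Fano surfaces.
\end{enumerate}
\end{lemma}

\begin{proof}
Lines have the least positive area among all homology classes. So they are not multiple covers, no bubbling occurs, and $\cF(\cE,J)$ is compact. The transversality and orientation theory for simple curves~\cite[Chapter~3]{MS} (see~\cite{LO} for bundles) now gives (1) and~(2). The first Chern class has degree $2$ on a line, so the dimension is $6+2\cdot2-\dim_\IR\PSL_2(\IC)+\dim B$. For~(3), the normal bundle of a line $\ell$ in a smooth cubic threefold is $\mathcal O\oplus\mathcal O$ or $\mathcal O(1)\oplus\mathcal O(-1)$ by~\cite{CG}. Hence $\HH^1(\ell,T_C|_\ell)=0$, and the operator is already surjective for fixed $b$.
\end{proof}

For $J$ regular, write $\cF:=\cF(\cE,J)$. Let $p\colon\mathcal Z\to\cF$ be the universal line, which is an oriented $S^2$-bundle, and let $q\colon\mathcal Z\to\cE$ be the evaluation map. We define
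$$
a:=p_!\,q^\ast\colon\HH^3(\cE,\IZ)\longrightarrow\HH^1(\cF,\IZ).
$$
This map commutes with restriction to the boundary. When $B$ is a point and $J$ is the complex structure of $C$, it is, up to sign, the pullback by the Abel--Jacobi map $\Fano C\to\IntJac(C)$.

\begin{lemma}\label{lem_four}
If $B$ is a point and $J$ is regular, then the $4$-form
$$
\Phi(\alpha_1,\ldots,\alpha_4):=\int_\cF a(\alpha_1)\cdots a(\alpha_4)
$$
does not depend on $J$, and it is a rational multiple of $\theta\wedge\theta$.
\end{lemma}

\begin{proof}
Independence follows from Lemma~\ref{lem_moduli} over an interval and from Stokes' theorem. Thus $\Phi$ is invariant under $\Symp(C)$, hence under the Zariski dense subgroup $\Gamma_J$ of $\Sp_{10}$. The invariants of $\Sp_{10}$ in $\wedge^4H_\IQ$ are spanned by $\theta\wedge\theta$.
\end{proof}

\subsection{Construction of the homomorphism}

Let $\cI\subset\pi_0\Symp(C)$ be the subgroup acting trivially on $H$. It contains $\cK(C)$. Given a symplectomorphism $\varphi$ whose class lies in $\cI$, let $\cE_\varphi\to S^1$ be its mapping torus and choose a regular family~$J$, so that $\cF$ is a closed oriented $5$-manifold. Denote by $dt$ the generator of $\HH^1(S^1,\IZ)$ and by $h\in\HH^2(\cE_\varphi,\IZ)$ the extension of the hyperplane class. The Wang sequence reads
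$$
0\longrightarrow\IZ\,(h\cdot dt)\longrightarrow\HH^3(\cE_\varphi,\IZ)\longrightarrow\HH^3(C,\IZ)\longrightarrow0.
$$
Choose a splitting $\alpha\mapsto\tilde\alpha$. We define $\tau(\varphi)\in V_\IZ$ to be the class of the $5$-form
\begin{equation}\label{eq_five}
(\alpha_1,\ldots,\alpha_5)\longmapsto\int_\cF a(\tilde\alpha_1)\cdots a(\tilde\alpha_5).
\end{equation}

\begin{proposition}\label{prop_tau}
This defines a homomorphism $\tau\colon\cI\to V_\IZ$, independent of the choices. It satisfies $\tau(g\varphi g^{-1})=g_\ast\tau(\varphi)$ for every $g\in\pi_0\Symp(C)$.
\end{proposition}

\begin{proof}
Any other splitting has the form $\tilde\alpha+\lambda(\alpha)\,h\cdot dt$ with $\lambda\in H$. By the projection formula $a(h\cdot dt)=dt$. This class is Poincar\'e dual to the fibre of $\cF\to S^1$ over a regular value $b$, which is the space of lines of the regular structure $J_b$. Since $dt\cdot dt=0$, the form~\eqref{eq_five} changes by $\pm\lambda\wedge\Phi$. This vanishes in $V$ by Lemma~\ref{lem_four}.

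Now let $B$ be a compact connected oriented surface with nonempty boundary, and let $\cE\to B$ be a bundle with monodromy in $\cI$. Take any regular family over $\partial B$ and extend it to $B$. Since $B$ retracts onto a graph, the restriction $\HH^3(\cE,\IZ)\to\HH^3(C,\IZ)$ is surjective. A splitting of it induces splittings over all the boundary circles. By Stokes' theorem on the $6$-manifold $\cF(\cE,J)$, the forms~\eqref{eq_five} of the boundary circles add up to zero.

Taking for $B$ an annulus, we see that $\tau(\varphi)$ depends neither on $J$ nor on the representative of the symplectic isotopy class. Taking a pair of pants, we get $\tau(\varphi\psi)=\tau(\varphi)+\tau(\psi)$. Finally, $g$ induces an isomorphism of symplectic bundles $\cE_\varphi\cong\cE_{g\varphi g^{-1}}$ which equals $g$ on the fibre, and this gives the last formula.
\end{proof}

\subsection{Relation with the Fano normal function}

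Let $\cU^+\to\cU$ be the family of Fano surfaces. It is a smooth connected quasi-projective variety. A point $(f,\ell_0)$ of $\cU^+$ determines an Abel--Jacobi map $u\colon\Fano{C_f}\to\IntJac(C_f)$ with base point $\ell_0$, and hence the homologically trivial cycle
$$
Z:=u_\ast[\Fano{C_f}]-(-u)_\ast[\Fano{C_f}].
$$
Integration of primitive $5$-forms over a chain bounding $Z$ defines a normal function~$\nu$. It is attached to the variation of Hodge structure $\mathbb V$ of weight $-1$ whose fibre is the quotient $V$ of $\HH_5(\IntJac(C),\IQ)=\wedge^5H_\IQ$.

\begin{theorem}[Collino--Naranjo--Pirola~\cite{CNP}]\label{th_CNP}
The primitive normal function $\nu$ of the cycle $Z$ is not torsion.
\end{theorem}

Since it comes from an algebraic cycle, $\nu$ is admissible~\cite{Saito}. Up to torsion it is the class of an extension
\begin{equation}\label{eq_ext}
0\longrightarrow\mathbb V\longrightarrow\mathbb E\longrightarrow\IQ(0)\longrightarrow0
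\end{equation}
of admissible variations of mixed Hodge structure on $\cU^+$. The fibre of $\mathbb E$ is spanned by $V$ and by a $5$-chain with boundary $Z$.

\begin{proposition}\label{prop_nonzero}
The homomorphism $\tau\circ m_C\colon\ker\rho_J\to V_\IZ$ is not zero.
\end{proposition}

\begin{proof}
Let $c\colon\pi_1(\cU^+)\to V$ be the cocycle which describes the local system~$\mathbb E$. Take a loop $\gamma^+$ in $\cU^+$ whose image $\gamma\in\Pi$ lies in $\ker\rho_J$. We claim that
\begin{equation}\label{eq_twice}
c(\gamma^+)=\pm2\,\tau(m_C(\gamma)).
\end{equation}
By Lemma~\ref{lem_moduli}(3) we can compute $\tau(m_C(\gamma))$ with the bundle of Fano surfaces $\cF\to S^1$ along $\gamma$. As $\rho_J(\gamma)=\id$, the intermediate Jacobians along $\gamma$ are all identified with the real torus $\mathbb T:=H_\IR/H$. The Abel--Jacobi maps, with base points given by $\gamma^+$, glue to a map $u\colon\cF\to\mathbb T$.

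For $\alpha\in\HH^1(\mathbb T,\IZ)=\HH^3(C,\IZ)$, the classes $u^\ast\alpha$ and $\pm a(\tilde\alpha)$ agree on a fibre of $\cF\to S^1$, with a sign independent of $\alpha$. This fibre is connected, so they differ by a multiple of~$dt$, and they are equal for a suitable splitting. Hence $u_\ast[\cF]\in\HH_5(\mathbb T,\IZ)=\wedge^5H$ represents $\pm\tau(m_C(\gamma))$. On the other hand, a chain bounding $Z$ is transported along $\gamma^+$ by adding to it the chain swept out by $Z$. After one turn it has changed, up to sign, by
$$
u_\ast[\cF]-(-u)_\ast[\cF]=2\,u_\ast[\cF],
$$
because $-\id$ acts by $-1$ on $\HH_5(\mathbb T,\IZ)$. This proves~\eqref{eq_twice}.

Assume that $\tau\circ m_C$ vanishes on $\ker\rho_J$. By~\eqref{eq_twice}, the cocycle $c$ factors through~$\Gamma_J$. The central element $-\id\in\Gamma_J$ acts by $-1$ on $V$, so $\HH^0(\Gamma_J,V)=\HH^1(\Gamma_J,V)=0$. Therefore $\HH^0(\cU^+,\mathbb E)$ maps isomorphically to $\IQ(0)$. By the theorem of the fixed part for admissible variations~\cite{SZ,Saito}, this space underlies a constant subvariation of $\mathbb E$. So~\eqref{eq_ext} splits as an extension of variations of mixed Hodge structure, and $\nu$ is torsion. This contradicts Theorem~\ref{th_CNP}.
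\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main1}]
Let $N\subset\ker\rho_J$ be a normal subgroup of $\Pi$. By Proposition~\ref{prop_tau}, the subgroup $\tau(m_C(N))$ of $V_\IZ$ is invariant under $\Gamma_J$. Since $\Gamma_J$ is Zariski dense and $V$ is irreducible, this subgroup is either zero or of rank $132$.

For $N=\ker\rho_J$ the rank is $132$, by Proposition~\ref{prop_nonzero}. Now take $N=m_C^{-1}(\cK(C))$. The group $(\ker\rho_J)/N$ embeds in $\Tor(C)$, so by Theorem~\ref{th_KS} it has no quotient isomorphic to $\IZ^{132}$. Thus $\tau(m_C(N))$ is not zero, and it has rank $132$. The inclusions
$$
\tau(m_C(N))\subset\tau(\cK(C))\subset V_\IZ
$$
show that $\tau(\cK(C))\cong\IZ^{132}$ and that the first inclusion has finite index.
\end{proof}

\begin{remark}
Let $\mathcal S$ be the space of symplectic forms on $C$ isotopic to the given one. By Moser's theorem the identity component of $\Diff(C)$ fibres over $\mathcal S$, and the boundary map $\pi_1(\mathcal S)\to\cK(C)$ is onto. So $\pi_1(\mathcal S)$ surjects onto $\IZ^{132}$ as well.
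\end{remark}

\section{Degenerations}\label{s_degen}

\subsection{Floer entropy and fixed loci}\label{ss_floer}

Let $M$ be either $C$ or $X$. The first is monotone and the second has $c_1=0$, so both are weakly monotone. Every $\varphi\in\Symp(M)$ thus has a fixed point Floer cohomology $\HF(\varphi)$, of finite dimension over the Novikov field. As $M$ is simply connected, this dimension depends only on the class of $\varphi$ in $\pi_0\Symp(M)$. The \emph{Floer entropy} of this class is
$$
\ent(\varphi):=\limsup_{k\to\infty}\frac1k\log\bigl(1+\dim\HF(\varphi^k)\bigr).
$$
It vanishes on classes of finite order. We write $\Lef$ for the Lefschetz number.

\begin{theorem}[Tonkonog~{\cite[Section~1]{Tonkonog}}]\label{th_Ton}
Let $\varphi$ and $s$ be commuting symplectomorphisms of a closed weakly monotone symplectic manifold $M$, with $s$ of finite order. Then $\dim\HF(\varphi)\geq|\Lef(\varphi_{|M^s})|$.
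\end{theorem}

The isotopies which leave the left hand side unchanged need not commute with~$s$. This is what makes the inequality useful here.

\subsection{Nodal degenerations}

We first apply Theorem~\ref{th_Ton} to $s=\sigma$.

\begin{proposition}\label{prop_entropy}
Let $\gamma\in\Pi$ and let $\lambda_1,\ldots,\lambda_{10}$ be the eigenvalues of $\rho_J(\gamma)$, ordered by decreasing modulus. Then $\ent(m_X(\gamma))\geq\log|\lambda_1\lambda_2|\geq\log|\lambda_1|$.
\end{proposition}

\begin{proof}
The second inequality holds because $\rho_J(\gamma)$ is symplectic. The parallel transport $\varphi$ along $\gamma$ commutes with $\sigma$, and its restriction to $X^\sigma=\Fano C$ represents the monodromy of the family of Fano surfaces. There are monodromy equivariant isomorphisms $\HH^1(\Fano C,\IQ)\cong\HH^3(C,\IQ)$ and $\HH^2(\Fano C,\IQ)\cong\wedge^2\HH^1(\Fano C,\IQ)$ (see~\cite{CG} and~\cite[Chapter~5]{Huybrechts}). With Poincar\'e duality they give
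$$
\Lef(\varphi^k_{|\Fano C})=2-2\sum_i\lambda_i^k+\sum_{i<j}(\lambda_i\lambda_j)^k.
$$
If $|\lambda_1|=1$ there is nothing to prove. Otherwise, let $k\to\infty$ along a sequence for which all the numbers $(\lambda_i/|\lambda_i|)^k$ tend to $1$, and divide this expression by $|\lambda_1\lambda_2|^k$. If $|\lambda_2|>1$, only the last sum contributes, and the limit is a positive integer. If $|\lambda_2|=1$, then $\lambda_2,\ldots,\lambda_9$ have modulus one and the limit is $8-2=6$. In both cases Theorem~\ref{th_Ton}, applied to $\varphi^k$, gives the bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main2}]
By the normal subgroup theorem of Margulis~\cite{Margulis}, a normal subgroup of $\Gamma_J$ either lies in $\{\pm\id\}$ or has finite index. By Proposition~\ref{prop_entropy}, all the elements of $\rho_J(\ker m_X)$ have spectral radius one, so this group does not have finite index. Hence $\rho_J(\ker m_X)\subset\{\pm\id\}$. Clearly $\ker m_X\subset\ker\rho_B$. The homomorphism of the statement is therefore well defined, and it is onto the first factor.

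Let $N:=m_X^{-1}(\cK(X))$. It is a normal subgroup of $\Pi$, contained in $\ker\rho_B$, and of finite index in it by Theorem~\ref{th_KS}. So $N$ contains a nonzero power of a nodal loop, whose image under $\rho_J$ has infinite order. Using the normal subgroup theorem again, $\rho_J(N)$ has finite index. This proves the last assertion. The image of $m_X(\Pi)$ thus contains a subgroup of finite index of the second factor and surjects onto the first, so it has finite index in the product.
\end{proof}

\subsection{Chordal degenerations}

The chordal cubic $f_\chordal$ is invariant under the unitary involution
$$
\iota\colon(x_0,x_1,x_2,x_3,x_4)\longmapsto(x_0,-x_1,x_2,-x_3,x_4).
$$
The invariant cubic forms are
$$
f=g(x_0,x_2,x_4)+x_0\,q_0(x_1,x_3)+x_2\,q_2(x_1,x_3)+x_4\,q_4(x_1,x_3),
$$
with $g$ cubic and the $q_i$ quadratic. Their base locus is the line $\Lambda$ of equations $x_0=x_2=x_4=0$, along which $C_f$ is smooth as soon as the $q_i$ have no common zero. By Bertini's theorem the set $\cU^\iota$ of smooth invariant forms is not empty. We take the base point in $\cU^\iota$ and we put $\Pi^\iota:=\pi_1(\cU^\iota)$.

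For $f\in\cU^\iota$ the fixed locus of $\iota$ on $C_f$ is the disjoint union of $\Lambda$ and of the plane cubic $E_f:=\{x_1=x_3=g=0\}$. The curve $E_f$ is smooth, since a singular point of it would be singular on $C_f$. We write $E$ for the curve over the base point. We obtain a third monodromy representation
$$
\rho_E\colon\Pi^\iota\longrightarrow\SL(\HH^1(E,\IZ))\cong\SL_2(\IZ).
$$

\begin{lemma}\label{lem_chordal}
The representation $\rho_E$ is surjective. The group $\Pi^\iota$ contains a chordal loop $z$, and $\rho_E(z)$ is unipotent and nontrivial.
\end{lemma}

\begin{proof}
The space $\cU^\iota$ is Zariski open in the product of $\IC^9$ with the space of smooth ternary cubic forms. So $\Pi^\iota$ surjects onto the fundamental group of the latter, whose monodromy is $\SL_2(\IZ)$.

The invariant form $x_0^3+x_4^3$ cuts $\cR$ in $12$ distinct points and does not vanish at $(1:0:0:0:0)$ or $(0:0:0:0:1)$. Take it as $f'$, and let $z$ be the corresponding chordal loop, joined to the base point inside $\cU^\iota$. The curves $E_f$ along this loop have equation
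$$
x_2(x_0x_4-x_2^2)+t(x_0^3+x_4^3)=0.
$$
For $t=0$ we get a line and a conic meeting transversally at two points, where the total space is smooth. This is a fibre of Kodaira type $I_2$, and its monodromy is the square of a transvection.
\end{proof}

\begin{lemma}\label{lem_elliptic}
Let $\gamma\in\Pi^\iota$ and let $\lambda$ be the spectral radius of $\rho_E(\gamma)$. Then both $m_C(\gamma)$ and $m_X(\gamma)$ have Floer entropy at least $\log\lambda$.
\end{lemma}

\begin{proof}
The parallel transport $\varphi$ on $C$ commutes with $\iota$, and
$$
\Lef(\varphi^k_{|C^\iota})=4-\tr\rho_E(\gamma)^k.
$$
The bound for $C$ follows from Theorem~\ref{th_Ton}.

Extend $\iota$ to the cubic fourfold by letting it fix $x_5$. The parallel transport $\psi$ on $X$ commutes with $s:=\sigma\iota$. Both $\sigma$ and $\iota$ are powers of $s$, so $X^s$ is the set of $\iota$-invariant lines of $C$. Since $E$ contains no line, such a line is either $\Lambda$ or joins a point $x\in E$ to a point $y\in\Lambda$. The line through $x$ and $y$ lies in $C$ if and only if
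$$
x_0\,q_0(y)+x_2\,q_2(y)+x_4\,q_4(y)=0.
$$
Thus $X^s$ consists of a point and of a curve $\widetilde E\subset E\times\Lambda$ which surjects onto $E$. This curve is smooth, as part of the fixed locus of an automorphism of finite order. The construction works in families over $\cU^\iota$, so $\HH^1(E,\IQ)$ embeds in $\HH^1(\widetilde E,\IQ)$ equivariantly for the monodromy. Hence the action $A$ of $\psi$ on $\HH^1(\widetilde E,\IQ)$ has spectral radius at least $\lambda$. The sequence $\Lef(\psi^k_{|X^s})+\tr A^k$ is bounded, and $\limsup|\tr A^k|^{1/k}$ is the spectral radius of $A$. We conclude again by Theorem~\ref{th_Ton}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th_main3}]
By Lemma~\ref{lem_chordal} there is a conjugate $z'$ of $z$ in $\Pi^\iota$ such that the unipotent matrices $\rho_E(z)$ and $\rho_E(z')$ have different fixed lines. For $n\geq1$ let $G_n\subset\Pi^\iota$ be the subgroup generated by $z^n$ and $z'^{\,n}$. Then $\rho_E(G_n)$ is a non-elementary subgroup of $\SL_2(\IZ)$. Every such subgroup contains a Schottky group, that is, a free group of rank two whose nontrivial elements have spectral radius greater than one.

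If $z^n$ acted trivially in $\pi_0\Symp(C)$ or in $\pi_0\Symp(X)$, so would the whole group~$G_n$. This contradicts Lemma~\ref{lem_elliptic}. All chordal loops being conjugate, the first assertion follows.

For the second, choose $n$ such that $z^n\in\ker\rho_J\cap\ker\rho_B$, which is possible by Section~\ref{ss_periods}. The smooth monodromies give a homomorphism
$$
G_n\longrightarrow\Tor(C)\times\Tor(X),
$$
whose target is amenable by Theorem~\ref{th_KS}. Let $G$ be its kernel. The group $\rho_E(G_n)$ is not amenable and its quotient by $\rho_E(G)$ is amenable, so $\rho_E(G)$ is not amenable. It is thus non-elementary and contains a Schottky group. Lift two free generators of the latter to $G$. They generate a free group, whose elements are smoothly trivial on $C$ and on $X$. By Lemma~\ref{lem_elliptic} its nontrivial elements have positive Floer entropy on both. In particular it embeds in $\Pi$, in $\cK(C)$ and in $\cK(X)$.
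\end{proof}

\begin{remark}
The commutator subgroup of this free group lies in the kernel of $\tau$. So the smooth isotopy class and the Johnson homomorphism together are still far from determining a symplectic mapping class of $C$.
\end{remark}

\section{Knotted Lagrangian spheres}\label{s_spheres}

A Lagrangian sphere $L\subset C$ has a Dehn twist $t_L\in\pi_0\Symp(C)$. In general the twist requires a parametrization of the sphere, up to isotopy and orthogonal transformations. For $S^3$ this choice is unique by Cerf's theorem~\cite{Cerf}, so $t_L$ depends only on the Lagrangian isotopy class of $L$. We have $t_{g(L)}=g\,t_L\,g^{-1}$ for every symplectomorphism $g$, and $t_L$ acts on $H$ by the transvection along $[L]$. Corollary~\ref{cor_main4} is contained in the following statement.

\begin{proposition}
Let $L\subset C$ be a Lagrangian sphere with $[L]\neq0$. For a Lagrangian sphere $L'$ smoothly isotopic to $L$, the element $\tau(t_{L'}t_L^{-1})\in V_\IZ$ depends only on the Lagrangian isotopy class of $L'$. The set of its values contains a lattice of rank $42$.
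\end{proposition}

\begin{proof}
We have $[L']=\pm[L]$, so $t_{L'}t_L^{-1}\in\cI$, and the first claim is clear. For $g\in\cK(C)$ the sphere $L'=g(L)$ is smoothly isotopic to $L$. By Proposition~\ref{prop_tau},
$$
\tau(t_{L'}t_L^{-1})=\tau(g)+\tau(t_L\,g^{-1}t_L^{-1})=(\id-t_{L\ast})\,\tau(g).
$$
By Theorem~\ref{th_main1}, $\tau(g)$ runs through a lattice of full rank in $V$. It remains to compute the rank of $\id-t_{L\ast}$ on $V$.

Write $H_\IQ=P\oplus W$, where $P$ is a symplectic plane containing $[L]$ and $W=P^\perp$. The transvection $t_{L\ast}$ lies in $\SL(P)$. As a representation of $\SL(P)$, the space $\wedge^kH_\IQ$ is the sum of $P\otimes\wedge^{k-1}W$ and of a trivial representation. So $V$ is the sum of a trivial representation and of $\binom84-\binom82=42$ copies of $P$. On each copy $\id-t_{L\ast}$ has rank one.
\end{proof}

If $L$ is the vanishing sphere of a nodal degeneration, then by Theorem~\ref{th_main1} we may restrict $g$ to $m_C(\Pi)\cap\cK(C)$ and still obtain a lattice of rank $42$. The spheres $g(L)$ are then vanishing spheres too. Thus infinitely many paths from $C$ to the discriminant give vanishing spheres which are smoothly isotopic and pairwise not Lagrangian isotopic.

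\begin{thebibliography}{99}

\bibitem{ACT}
D.~Allcock, J.~A. Carlson, and D.~Toledo.
The moduli space of cubic threefolds as a ball quotient.
{\em Mem. Amer. Math. Soc.}, 209(985), 2011.

\bibitem{Beauville}
A.~Beauville.
Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes.
In {\em Complex analysis and algebraic geometry}, Lecture Notes in Math. 1194, pages 8--18. Springer, 1986.

\bibitem{BD}
A.~Beauville and R.~Donagi.
La vari\'et\'e des droites d'une hypersurface cubique de dimension $4$.
{\em C. R. Acad. Sci. Paris S\'er. I Math.}, 301:703--706, 1985.

\bibitem{BCS}
S.~Boissi\`ere, C.~Camere, and A.~Sarti.
Cubic threefolds and hyperk\"ahler manifolds uniformized by the 10-dimensional complex ball.
\texttt{arXiv:1801.00287}.

\bibitem{CT}
J.~A. Carlson and D.~Toledo.
Discriminant complements and kernels of monodromy representations.
{\em Duke Math. J.}, 97:621--648, 1999.

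\bibitem{Cerf}
J.~Cerf.
{\em Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}.
Lecture Notes in Math. 53. Springer, 1968.

\bibitem{CG}
C.~H. Clemens and P.~A. Griffiths.
The intermediate Jacobian of the cubic threefold.
{\em Ann. of Math. (2)}, 95:281--356, 1972.

\bibitem{Collino}
A.~Collino.
The fundamental group of the Fano surface, I.
In {\em Algebraic threefolds}, Lecture Notes in Math. 947, pages 209--218. Springer, 1982.

\bibitem{CNP}
A.~Collino, J.~C. Naranjo, and G.~P. Pirola.
The Fano normal function.
{\em J. Math. Pures Appl. (9)}, 98:346--366, 2012.

\bibitem{Hain}
R.~Hain.
Torelli groups and geometry of moduli spaces of curves.
In {\em Current topics in complex algebraic geometry}, MSRI Publ. 28, pages 97--143. Cambridge Univ. Press, 1995.

\bibitem{Huybrechts}
D.~Huybrechts.
{\em The geometry of cubic hypersurfaces}.
Cambridge Univ. Press, 2023.

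\bibitem{Johnson}
D.~Johnson.
An abelian quotient of the mapping class group $\mathcal I_g$.
{\em Math. Ann.}, 249:225--242, 1980.

\bibitem{KS6}
M.~Kreck and Y.~Su.
Mapping class group of manifolds which look like the product of two spheres.
\texttt{arXiv:1907.05693}.

\bibitem{KSHK}
M.~Kreck and Y.~Su.
Finiteness and infiniteness results for Torelli groups of (hyper-)K\"ahler manifolds.
{\em Math. Ann.}, 381, 2021.

\bibitem{Kronheimer}
P.~B. Kronheimer.
Some non-trivial families of symplectic structures.
Preprint, 1997.

\bibitem{LO}
H.~V. L\^e and K.~Ono.
Parameterized Gromov--Witten invariants and topology of symplectomorphism groups.
In {\em Groups of diffeomorphisms}, Adv. Stud. Pure Math. 52, pages 51--75. Math. Soc. Japan, 2008.

\bibitem{LS}
E.~Looijenga and R.~Swierstra.
The period map for cubic threefolds.
{\em Compos. Math.}, 143:1037--1049, 2007.

\bibitem{Margulis}
G.~A. Margulis.
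{\em Discrete subgroups of semisimple Lie groups}.
Springer, 1991.

\bibitem{MS}
D.~McDuff and D.~Salamon.
{\em $J$-holomorphic curves and symplectic topology}, second edition.
Amer. Math. Soc., 2012.

\bibitem{Saito}
M.~Saito.
Admissible normal functions.
{\em J. Algebraic Geom.}, 5:235--276, 1996.

\bibitem{Seidel}
P.~Seidel.
Lectures on four-dimensional Dehn twists.
In {\em Symplectic 4-manifolds and algebraic surfaces}, Lecture Notes in Math. 1938, pages 231--267. Springer, 2008.

\bibitem{SS}
N.~Sheridan and I.~Smith.
Symplectic topology of K3 surfaces via mirror symmetry.
{\em J. Amer. Math. Soc.}, 33:875--915, 2020.

\bibitem{SmithQuadrics}
I.~Smith.
Floer cohomology and pencils of quadrics.
{\em Invent. Math.}, 189:149--250, 2012.

\bibitem{SmithCubic}
I.~Smith.
Irrationality and monodromy for cubic threefolds.
\texttt{arXiv:1908.06667}.

\bibitem{SZ}
J.~Steenbrink and S.~Zucker.
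Variation of mixed Hodge structure, I.
{\em Invent. Math.}, 80:489--542, 1985.

\bibitem{Tonkonog}
D.~Tonkonog.
Commuting symplectomorphisms and Dehn twists in divisors.
{\em Geom. Topol.}, 19:3345--3403, 2015.

\end{thebibliography}

\end{document}
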